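\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs,stmaryrd}
\usepackage[margin=3cm]{geometry}

\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\OO}{\mathscr O}
\newcommand{\X}{\mathscr X}
\newcommand{\cV}{\mathscr V}
\newcommand{\cL}{\mathscr L}
\newcommand{\cP}{\mathscr P}
\newcommand{\cE}{\mathscr E}
\newcommand{\cC}{\mathscr C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\bw}{{\bar w}}
\newcommand{\dd}{\mathrm d}
\newcommand{\ord}{\mathrm{ord}}
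\newcommand{\ab}{\mathrm{ab}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Nv}{\mathrm N_v}
\newcommand{\Hf}{\widetilde H^1_f}
\newcommand{\ot}{\otimes}
\newcommand{\hot}{\mathbin{\hat\otimes}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{The universal $p$-adic Gross--Zagier formula at exceptional zeros}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Disegni's universal $p$-adic Gross--Zagier formula computes the first derivative of a $p$-adic $L$-function across the selfdual locus of a Hida family for $\GL_2\times\mathrm{GU}(1)$ over a totally real field. It gives the $p$-adic heights of Heegner cycles at classical points that are not exceptional. We remove this restriction. At a point with $r$ exceptional primes (in this setting they split in the CM field), the $p$-adic $L$-function vanishes to order at least $2r+1$. We prove that its term of degree $2r+1$, in all the weight, anticyclotomic and cyclotomic variables, is an extended regulator of Heegner cycles. The formula is exact, holds in arbitrary weight, and does not assume that $\mathcal L$-invariants are nonzero.

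We also compute the leading term of the universal Heegner class at such a point. In weight two, if one $\mathcal L$-invariant is nonzero, we show that the order of vanishing is exactly $2r+1$ if and only if the complex analytic rank is one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements of the main results}

Perrin-Riou \cite{PR} expressed the $p$-adic height of a Heegner point as the first cyclotomic derivative of a $p$-adic $L$-function. Disegni \cite{Di22} extended her formula to Heegner cycles of arbitrary weight over totally real fields, and showed that all these formulas are specialisations of one identity over a Hida family. His formula for a fixed representation requires it to be non-exceptional, meaning that the $p$-adic $L$-function has no trivial zero. For the representations that this hypothesis excludes, the identity over the family specialises to $0=0$.

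Since the work of Mazur--Tate--Teitelbaum \cite{MTT}, one expects in that case a formula relating a higher derivative to a determinant of heights on an extended Selmer group. The universal formula does not give this directly. It describes the $p$-adic $L$-function only on the first infinitesimal neighbourhood of the selfdual locus, whereas $r$ exceptional primes call for a derivative of order $2r+1$ across that locus.

We prove the expected formula, in all the variables of the family (Theorem \ref{A}). Along the way we find the leading term of the universal Heegner class (Theorem \ref{B}). The weight variables then give a non-vanishing result for the regulator (Theorem \ref{C}).

\subsection{The formula}

\subsubsection{Setting}
Let $p$ be any prime, $F$ a totally real field, and $E/F$ a CM extension with quadratic character $\eta$. We keep the normalisations of \cite{Di22}. Thus $\mathbf B\supset\A_E$ is an incoherent, totally definite quaternion algebra that is split at $p$, $\mathrm G=\mathbf B^\times$, and $\mathrm H=\mathrm{Res}_{E/\Q}\mathbf G_m$; a dash denotes the quotient by $\mathrm{Res}_{F/\Q}\mathbf G_m$.

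Let $\Pi=\pi\ot\chi$ be an ordinary cuspidal automorphic representation of $(\mathrm G\times\mathrm H)'$, of any cohomological weight, over a sufficiently large $p$-adic field $L$. Let $\omega$ be the central character of $\pi$, and put $V=V_{\pi|G_E}\ot\chi$, $V^\vee=V^*(1)$. We assume that $\Pi$ is \emph{locally distinguished}: it has a nonzero $\mathrm H'(\A)$-invariant functional. This functional is then unique up to scalars, and $\varepsilon(V)=-1$. Heegner cycles define an invariant map
$$P_\Pi\colon\Pi\to H^1(E,V),$$
and the normalised local toric periods define a nonzero bi-invariant form $Q$ on $\Pi\times\Pi^\vee$. In the notation of \cite[\S1.2]{Di22}, our $Q(f_1,f_2)$ is $(f_3,f_4)_\Pi\cdot Q\bigl(\frac{f_1\ot f_2}{f_3\ot f_4}\bigr)$, which is independent of $f_3,f_4$.

The representation $\Pi$ is a smooth point $z$ of a Hida family $\X^\sharp$ for $\mathrm G\times\mathrm H$, of dimension at least $2[F:\Q]+2$. Let $\X\subset\X^\sharp$ be the selfdual locus, where $\omega\chi_{|\A_F^\times}=1$, and let $(R,\fm)$ be the completed local ring of $\X^\sharp$ at $z$. There are a deformation $\cV$ of $V$ over $R$ and a $p$-adic $L$-function $\cL_p\in R$. If $\cL_p\in\fm^k$, we write $\dd^k\cL_p$ for its image in $\mathrm{Sym}^k(\fm/\fm^2)$.

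\subsubsection{Exceptional places}
For $w|v|p$, let $0\to V_w^+\to V_w\to V_w^-\to0$ be the ordinary filtration, and let $\alpha_v$ be the character of $V_{\pi,v}^+(-1)$. The characters of $V_w^+(-1)$ and $V_w^-$ are
$$\mu_w=\chi_w\cdot\alpha_v\circ N_{E_w/F_v},\qquad \mu_w^-=\chi_w\cdot(\omega_v\alpha_v^{-1})\circ N_{E_w/F_v}.$$
We use the same letters for the deformations of all these characters over $R$, and write $\dd\mu_w$, etc., for their logarithmic derivatives at $z$, with values in $\fm/\fm^2$.

The places $w$ and $v$ are \emph{exceptional} if $V_w^-$ is trivial. Local distinction then forces $v$ to split, $v=w\bw$. Both places are exceptional, $\pi_v$ is special of weight two, and $V_w\cong V_\bw$ is an extension of $L$ by $L(1)$ with nonzero monodromy \cite[\S\S2.5, 6.4]{Di22}. We scale the identifications $V_w^+=L(1)$, $V_w^-=L$ so that the extension class $q_v\in F_v^\times\hot L$ has valuation $1$. Let $S$ be the set of exceptional places of $E$, and write $|S|=2r$. For $w\in S$, put
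$$\ell_w:=\dd\mu_w(q_v)\in\fm/\fm^2.$$
For a number field $K$, let $\Gamma_K$ be the Galois group of its maximal abelian extension unramified outside $p$. Along the cyclotomic twists of $\chi$, the form $\ell_w$ becomes the usual $\mathcal L$-invariant $\mathcal L_v$, the image of $q_v$ in $\Gamma_F\hot L$.

The interpolation factor $e_{p\infty}(V)$ of \cite[\S1.4]{Di22} contains, in its inverse gamma factor at each $w\in S$, the vanishing term $L(V_w^{+,*}(1))^{-1}=1-\mu_w(\varpi_w)^{-1}$. Let $e^*_{p\infty}(V)\in L^\times$ be what remains when these $2r$ terms are omitted.

\subsubsection{The extended regulator}
Nekov\'a\v r's Selmer group \cite{Ne} sits in an exact sequence
$$0\to\bigoplus_{w\in S}L\cdot[q_w]\to\Hf(E,V)\to H^1_f(E,V)\to0,$$
where $[q_w]$ is the image of $1\in V_w^-$. The dual identifications give classes $[q_w^\vee]\in\Hf(E,V^\vee)$. The Bockstein map of $\cV$, followed by global duality, is the Nekov\'a\v r--Venerucci height pairing \cite[\S5.3]{Di22}
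$$h\colon\Hf(E,V)\ot\Hf(E,V^\vee)\to\fm/\fm^2 .$$
Up to a sign independent of $w$, which we absorb into $[q_w^\vee]$, we have $h([q_{w'}],[q_w^\vee])=\delta_{ww'}\ell_w$ (Lemma \ref{locht}). Given $P\in H^1_f(E,V)$ and $P^\vee\in H^1_f(E,V^\vee)$, choose lifts $\tilde P$, $\tilde P^\vee$ and set
$$\Reg(P,P^\vee):=\det\begin{pmatrix}\mathrm{diag}(\ell_w)_{w\in S}&h([q_w],\tilde P^\vee)_{w\in S}\\ h(\tilde P,[q_w^\vee])_{w\in S}&h(\tilde P,\tilde P^\vee)\end{pmatrix}\in\mathrm{Sym}^{2r+1}(\fm/\fm^2).$$
This is bilinear in $P$, $P^\vee$ and does not depend on the lifts.

\subsubsection{Statement}
After its published correction, \cite{Di22} proves its formulas under the condition
$$(\star)\qquad\text{each $v|p$ that is nonsplit in $E$ is inert, and the $p$-adic character $\chi_v$ is unramified.}$$
We need it only in order to quote those formulas. It is empty when all $v|p$ split in $E$.

\begin{theoA}\label{A}
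Let $\Pi$ be ordinary and locally distinguished, and assume $(\star)$. Then $P_\Pi$ takes values in $H^1_f(E,V)$, we have $\cL_p\in\fm^{2r+1}$, and for all $f_1\in\Pi$, $f_2\in\Pi^\vee$,
$$\Reg\bigl(P_\Pi(f_1),P_{\Pi^\vee}(f_2)\bigr)=e^*_{p\infty}(V)^{-1}\cdot\dd^{2r+1}\cL_p\cdot Q(f_1,f_2).$$
\end{theoA}

The case $r=0$ is \cite[Theorem B]{Di22}. In a cyclotomic direction in which no $\mathcal L_v$ vanishes, the left-hand side is $\prod_v\mathcal L_v^2$ times
$$h(\tilde P,\tilde P^\vee)-\sum_{w\in S}h(\tilde P,[q_w^\vee])\,h([q_w],\tilde P^\vee)/\mathcal L_v .$$
For elliptic curves this last expression is Schneider's norm-adapted height. Thus the formula has the shape predicted in \cite{MTT} and, in several variables, in \cite{Di20}.

The closest earlier results concern an elliptic curve over $\Q$, with $\chi=1$ and $r=1$. Under some further hypotheses, Venerucci \cite{Ve} treated the weight and cyclotomic variables, and Disegni \cite{Di20} the cyclotomic and anticyclotomic ones. In both works the highest cyclotomic derivative is reached through Beilinson--Kato classes, which are not available over totally real fields. For exceptional zeros in analytic rank zero, see \cite{GS,Sp,BDJ}.

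\subsection{The universal Heegner class}
Choose a place $w$ above each exceptional $v$, namely the one given by the upper left entry of the embedding $E_v\subset M_2(F_v)$. Let $S^+$ be the set of these places. On $\X$ we have $\ell_\bw=-\ell_w$. Let $\cP(f)$ be the universal Heegner class over $\X$, evaluated at a section $f$ of the universal ordinary representation. In \S\ref{local} we attach to $f$ an explicit vector $f^\flat\in\Pi$.

\begin{theoA}\label{B}
Let $\Pi$ be ordinary and locally distinguished. Then $P_\Pi(f^\flat)$ lifts to some $\tilde P\in\Hf(E,V)$. The class $\cP(f)$ vanishes to order at least $r$ at $z$, and in $\Hf(E,V)\ot\mathrm{Sym}^rT_z^*\X$ we have
$$\dd^r\cP(f)=\prod_{w\in S^+}\ell_w\cdot\tilde P-\sum_{w\in S^+}\ \prod_{w'\in S^+-\{w\}}\ell_{w'}\cdot\Bigl(h(\tilde P,[q_w^\vee])\,[q_w]-h(\tilde P,[q_\bw^\vee])\,[q_\bw]\Bigr).$$
\end{theoA}

The right-hand side is, up to a nonzero scalar, the vector of sub-Pfaffians of the skew-symmetric height pairing along $\X$ on $\tilde P$ and the $[q_w]$. Hence, when $P_\Pi\ne0$ and $\dim H^1_f(E,V)=1$, this is the formula predicted by \cite[Conjecture Pf]{Di22}. For one exceptional prime, derivative formulas of this kind are due to Castella \cite{Ca} and Molina Blanco \cite{MB}.

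\subsection{Applications}
By Theorem \ref{A}, if $\cL_p$ vanishes to order exactly $2r+1$ in some direction, then Heegner cycles give a nonzero element of $H^1_f(E,V)$. This extends \cite[Theorem A.1]{Di22} to exceptional $\Pi$. A converse requires the non-vanishing of a $p$-adic regulator, which the weight variables allow us to prove.

\begin{theoA}\label{C}
In Theorem \ref{A}, suppose that $\Pi$ has trivial weight (that is, $\pi$ has parallel weight two and $\chi$ has finite order), and that $\mathcal L_v\neq0$ for at least one exceptional $v$. Then
$$\ord_z\,\cL_p=2r+1\quad\Longleftrightarrow\quad\ord_{s=0}\,L(V,s)=1 .$$
\end{theoA}

By \cite{BDGP}, $\mathcal L_v\ne0$ if $\pi$ comes from an elliptic curve whose $j$-invariant lies in $\Q_p\subset F_v$. For elliptic curves over $\Q$, this use of the weight variable goes back to \cite{BD,Ve}.

\subsection{Outline of the proofs}
Each $w\in S$ forces $\cL_p$ to vanish where $\mu_w$ is trivial. If these $2r$ loci were in general position, $\cL_p$ would lie in the product of their ideals. The regulator lies in that product too. An element of degree $2r+1$ of such a product is determined by its restriction to the first-order neighbourhood of $\X$ (Lemma \ref{alg}), and there the universal formula applies.

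The family has too few variables for this general position to hold. In \S\ref{aux} we create more, by taking a limit of twists by tamely ramified characters. In \S\S\ref{an}--\ref{heeg} we show that the $p$-adic $L$-function and the Heegner classes survive in the limit and vanish where they should. The theorems are proved in \S\ref{final}.

Several of the tools are borrowed. The limit is a variant of Taylor--Wiles patching \cite{TW}; ultrafilters were used to patch Heegner points by Sweeting \cite{Sw}. The divisibilities come from `improved' $p$-adic $L$-functions and classes, in the spirit of \cite{GS,BDJ,Ca}. Products of local augmentation ideals bound orders of vanishing in \cite{BG}, following \cite{Sp}. The Rankin--Selberg construction of \S\ref{an} follows Hida's method \cite{Hi}.

\subsubsection*{What is left open}
Suppose that $\varepsilon(V)=-1$ and that $V$ is exceptional at a place that is nonsplit in $E$. The relevant quaternion algebra is then ramified at that place, so this case lies outside the setting of \cite[Theorem B]{Di22} and of Theorem \ref{A}. We expect a similar formula but do not prove it. Our method needs infinitely many unramified anticyclotomic characters at each exceptional place.

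\subsection{Notation}
We write $\varpi_v$, $\Nv$ and $\zeta_v$ for a uniformiser, the residue cardinality and the local zeta function at $v$. We put
$$\mathsf d(y)=\mat y001,\qquad\mathsf n(x)=\mat1x01,\qquad\mathsf w=\mat01{-1}0,\qquad\mathsf w_0=\mat0110 .$$
Local additive characters $\psi_v$ have level zero. A set of places of $F$ also stands for the set of places of $E$ above it. For $r=0$, Theorems \ref{A} and \ref{B} are in \cite{Di22}, so \emph{we assume from now on that $r\geq1$.}

\section{Hida families near an exceptional point}

\subsection{Results that we use}\label{used}
Let $\fu\subset R$ be the ideal of $\X$, and put $R_0=R/\fu$, $\cV_0=\cV/\fu\cV$. Under $(\star)$, let $\fs\supset\fu$ be the ideal of the locus in $\X$ where $(\star)$ continues to hold.

\smallskip\noindent
(H) \emph{Hida theory} \cite[\S\S3.1--3.3, 4.4]{Di22}. The family $\X^\sharp$ is finite over the weight space and \'etale at $z$. A tangent vector at $z$ is therefore the same as an arbitrary triple
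$$(\dd\alpha,\dd\omega,\dd\chi)\in\Hom(\OO_{F,p}^\times,L)\times\Hom(\Gamma_F,L)\times\Hom(\Gamma_E,L).$$
The points above characters of finite order are the classical points of trivial weight. They are Zariski-dense in $\X^\sharp$, and more generally in the component through $z$ of any locus on which the weight is trivial on a given closed subgroup. The tame conductor $\fn$ of $\pi$ is constant on the classical points. For $v\nmid p$, the local values $L_v(1/2,\pi_E\ot\chi)$ and $L_v(1,\pi,\ad)$ are interpolated by functions that are units at $z$, by purity.

\smallskip\noindent
(L) \emph{The $p$-adic $L$-function} (\cite{Di23}, \cite[\S1.4]{Di22}). We have $\cL_p\in\fu$. At points $z'=(\sigma,\chi')$ of trivial weight in a Zariski neighbourhood of $z$,
\begin{equation}\label{interp}
\cL_p(z')=C_0\cdot\prod_{v|p}\frac{\gamma(\alpha_v^2\omega_v^{-1}|\cdot|_v^2)}{\prod_{w|v}\gamma(\mu_w|\cdot|_w)}\cdot\frac{L^{(p)}(1/2,\sigma_E\ot\chi')}{L^{(p)}(1,\sigma,\ad)} .
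\end{equation}
The gamma factors are taken for the standard global additive character, and $C_0\neq0$ depends only on $E/F$ and $p$.

\smallskip\noindent
(P) \emph{The universal Heegner class} \cite[Theorem C, \S6.3, \S A.2]{Di22}. Let $Z_m$ be the Shimura curve for $(\mathrm G\times\mathrm H)'$ of level $p^m$ at $p$ and fixed tame level. Put $M_m=H_1(\overline Z_m,\Z_p)^{\ord}$ and $M=\varprojlim M_m$. A section $f$ of the universal ordinary representation gives a Hecke- and Galois-equivariant map from $M$ to $\cV_{|\X}$, near $z$. Then $\cP(f)$ is the image under $f$ of
\begin{equation}\label{defP}
\lim_m\ \frac{p^{m[F:\Q]}}{|Y'_m|}\sum_{y\in Y'_m}\mathrm{AJ}\bigl([y\gamma_m]e^{\ord}\bigr)\,\mathrm U_p^{-m}.
\end{equation}
Here $Y_m'$ is a ring class group of $E$, the fraction is eventually constant, $[y\gamma_m]\in Z_m(E^{\ab})$ is a CM point, and $\gamma_m\in\GL_2(F_p)$ equals $\mat{p^m}101$ at split places. The class lies in $\Hf(E,\cV_0)\subset H^1(E,\cV_0)$. At a classical point $\Pi'$ whose weight is trivial or equal to that of $\Pi$, it specialises to $P_{\Pi'}(\gamma^{\ord}f)$. The map $\gamma^{\ord}$ from $\Pi'^{\ord}$ to the toric coinvariants of $\Pi'$ is a product of local maps. Its smooth factor at a split place $v|p$ is
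$$\gamma_v^{\ord}f_v=\Nv^m\alpha_v(\varpi_v)^{-m}\mat{\varpi_v^m}101f_v\qquad(m\gg0).$$
The same holds for sections $f^\vee$ of the dual family.

\smallskip\noindent
(GZ) \emph{The universal formula} \cite[Theorem D and Correction, \S\S4.3--4.4]{Di22}. Let $h_{\cV}$ be the Bockstein pairing of $\cV$ over $R_0$, with values in $\fu/\fu^2$. Under $(\star)$,
\begin{equation}\label{GZ}
h_{\cV}(\cP(f),\cP(f^\vee))\equiv\cC(f,f^\vee)\cdot\cL_p\pmod{\fu\fs}.
\end{equation}
The function $\cC(f,f^\vee)$, denoted $((f_3,f_4))\mathscr Q\bigl(\frac{f\ot f^\vee}{f_3\ot f_4}\bigr)$ in \emph{loc.\ cit.}, is regular near $z$. It is nonzero at $z$ for suitable $f$, $f^\vee$. At a classical point it is a product of local terms. Those away from $p\infty$ are the local factors of $Q$, and the one at a split $v|p$ is unchanged by unramified twists of $\chi_v$. As a product of local identities \cite[\S\S A.3--A.4]{Di22}, we have
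\begin{equation}\label{Qord}
Q(\gamma^{\ord}f,\gamma^{\ord}f^\vee)=e_{p\infty}\cdot\cC(f,f^\vee).
\end{equation}

\subsection{Coordinates}\label{coord}
For $w\in S$, let $J_w\subset R$ be the ideal of the locus where $\mu_w$ is unramified. It is generated by the elements $\log\mu_w(x)$, for $x$ in a basis of $\OO_{F,v}^\times\hot L$.

Consider the tangent vectors with $\dd\omega=0$, with $\dd\alpha$ arbitrary, and with $\dd\chi$ anticyclotomic and unramified outside $S$. They are killed by $\fu$ and $\fs$. On them, the restrictions to the units of $\dd\mu_w=\dd\alpha_v+\dd\chi_w$ and $\dd\mu_\bw=\dd\alpha_v-\dd\chi_w$ are arbitrary. Hence $R$ is a power series ring in a set of coordinates that contains:
\begin{itemize}
\item generators $u_i$ of $\fu$ and, under $(\star)$, elements $s_j$ such that $\fs=(u_i,s_j)$;
\item the above generators of all the ideals $J_w$.
\end{itemize}
We fix such coordinates. The ideals $\fu$, $\fu\fs$ and $J_w$ are then generated by monomials.

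The class $q_v\in H^1(F_v,L(1))$ deforms to a class with coefficients in $R(1)\ot\alpha_v^2\omega_v^{-1}$. The first obstruction to such a deformation is a cup product, so we get the Greenberg--Stevens relation
\begin{equation}\label{GS}
\dd(\alpha_v^2\omega_v^{-1})(q_v)=0 .
\end{equation}
Since $\mu_w\mu_\bw=\alpha_v^2\omega_v^{-1}\cdot(\omega\chi)_{|F_v^\times}$, it follows that
\begin{equation}\label{sum}
\ell_w+\ell_\bw=\dd(\omega\chi_{|\A_F^\times})(q_v)\quad\text{is a linear form in the $u_i$.}
\end{equation}

\subsection{Local computations}\label{local}

\begin{lemm}\label{dist}
Let $v=w\bw$ be a split place above $p$, and let $f_v$ be the ordinary vector in the smooth local component of an ordinary representation whose weights at $v$ are minimal. In the toric coinvariants,
\begin{align*}
\gamma_v^{\ord}f_v&=\zeta_v(1)\,(1-\mu_w(\varpi_v)^{-1})\,f_v&&\text{if $\mu_w$ is unramified},\\
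\gamma_v^{\ord}f_v&=\alpha_v(-1)\zeta_v(1)\,(1-\mu_\bw(\varpi_v)^{-1})\,\mathsf w_0f_v&&\text{if $\mu_\bw$ is unramified}.
\end{align*}
\end{lemm}

\begin{proof}
Here $\alpha_v$ and $\chi_w$ stand for their smooth parts, and the coinvariants satisfy $\mathsf d(x)f'=\chi_w(x)^{-1}f'$. Put $\gamma=\mat{\varpi_v^m}101$. We have $\mathrm U_v^mf_v=\sum_j\mat{\varpi_v^m}j01f_v$, with $j$ running modulo $\varpi_v^m$. The non-units $j$ contribute $\mathsf d(\varpi_v)\mathrm U_v^{m-1}f_v$. A unit $j$ contributes $\mathsf d(j)\gamma\mathsf d(j)^{-1}f_v$, whose class is $\mu_w(j)^{-1}\gamma f_v=\gamma f_v$. Thus
$$\alpha_v(\varpi_v)^m(1-\mu_w(\varpi_v)^{-1})f_v=\Nv^m(1-\Nv^{-1})\gamma f_v,$$
which is the first formula. Conjugation by $\mathsf w_0$ exchanges $w$ and $\bw$, and $\mathsf w_0\gamma=\gamma\mat{-1}0{\varpi_v^m}1$. This gives the second.
\end{proof}

For a section $f$, define $f^\flat\in\Pi$ as a representative of $\gamma^{\ord}f(z)$ would be defined, except that at each exceptional $v$ we replace $\gamma_v^{\ord}f_v$ by $\zeta_v(1)f_v$. Define $f^{\vee\flat}$ in the same way. Then
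\begin{equation}\label{Qflat}
Q(f^\flat,f^{\vee\flat})=e^*_{p\infty}(V)\cdot\cC(f,f^\vee)(z).
\end{equation}
To see this, twist $\chi_v$ in the local identity behind \eqref{Qord} by a nontrivial unramified character $(\nu_w,\nu_w^{-1})$ of finite order. By Lemma \ref{dist}, whose proof is local, the left-hand side has the factor $(1-\nu_w(\varpi_v)^{-1})(1-\nu_w(\varpi_v))$. This is the factor omitted from $e_{p\infty}$. Cancel it, and let $\nu_w$ tend to $1$ on the complex unit circle.

\begin{lemm}\label{locht}
Let $w\in S$, $x\in\Hf(E,V)$, $x^\vee\in\Hf(E,V^\vee)$. Let $x_w,x_w^\vee\in H^1(E_w,L(1))=F_v^\times\hot L$ be their components at $w$. Then
$$h(x,[q_w^\vee])=\pm\dd\mu_w(x_w),\qquad h([q_w],x^\vee)=\pm\dd\mu_w^-(x_w^\vee),\qquad[q_{w'}]_w=\pm\delta_{ww'}q_v,$$
with signs independent of $w$.
\end{lemm}

\begin{proof}
This is a standard computation, cf.\ \cite[\S11.4]{Ne}. The Bockstein of $[q_w]$ is the image in $\widetilde H^2_f(E,V)$ of the local Bockstein of $1\in H^0(E_w,V_w^-)$, which is $\dd\mu_w^-$. Its global pairing with $x^\vee$ is the local Tate pairing of $\dd\mu_w^-$ with $x_w^\vee$. The Bocksteins of $\cV$ and $\cV^*(1)$ are adjoint up to sign, and the character of $(\cV^*(1))_w^-$ is $\mu_w^{-1}$. So the first formula follows in the same way. The last one is the definition of the extension class.
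\end{proof}

\section{Auxiliary variables}\label{aux}

Fix sections $f$, $f^\vee$. Fix a finite set $\Sigma$ of finite places of $F$ that contains those above $p$ and those at which $E/\Q$ or any of the data are ramified. We require that $\Sigma$ also contains a place $v_0\nmid p$ at which everything is unramified, and that $\OO_E[1/\Sigma]$ has class number one.

\subsection{Tame characters}
The representation $V_\pi$ is absolutely irreducible, and its image contains nontrivial unipotent elements, coming from an exceptional place. So the Zariski closure of the image contains $\mathrm{SL}_2$. As $\mathrm{SL}_2$ is connected and perfect, every term after the first in the derived series of $G_E$ has Zariski-dense image in $\mathrm{SL}_2$. In particular $V$ is irreducible, and we may fix
$$g_0\in G_{E^{\ab}}\quad\text{such that $g_0-1$ is invertible on $V$.}$$

\begin{lemm}\label{chars}
There is an integer $b\geq0$ with the following property. For each $w\in S^+$ and $n\geq1$, there are a place $\fq_{w,n}\notin\Sigma$ of $E$, split over $F$, and a homomorphism $\lambda_{w,n}\colon\A_E^{\infty\times}/E^\times\to\Z/p^n$, such that:
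\begin{enumerate}
\item $\lambda_{w,n}$ is unramified outside $\fq_{w,n}$, equals $p^b\ord_w$ on $E_w^\times$, and is zero at the other places in $\Sigma$;
\item as $n\to\infty$, suitable Frobenius elements at $\fq_{w,n}$ converge in $G_{E,\Sigma}$ to the image of an element $g_w\in G_{E^{\ab}}$ whose trace on $V_\pi$ is different from $2$;
\item the places $\fq_{w,n}$ have distinct residue characteristics.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $U=\OO_E[1/\Sigma]^\times$, and trivialise $\Z_p(1)$. The Kummer map $G_{E(\mu_{p^\infty})}\to\Hom(U,\Z_p)$ has open image. Taking commutators with an element on which the cyclotomic character is nontrivial, we see that $G_{E^{\ab}}$ still has open image. So $-p^b\ord_w$ is in the image of $G_{E^{\ab}}$, for some $b$. Its preimage contains a coset of the second derived group of $G_E$, hence an element $g_w$ whose trace is not $2$.

By Chebotarev's theorem there are primes $\fq_{w,n}$ of degree one satisfying (2) and (3), whose Frobenius agrees with $g_w$ on $E(\mu_{p^n},U^{1/p^n})$. The $p^n$-th power residue symbol at $\fq_{w,n}$ then equals $-p^b\ord_w$ on $U$. The sum of this symbol and of $p^b\ord_w$ is thus a character of $(E_\Sigma^\times\times\widehat\OO_E^{\Sigma,\times})/U=\A_E^{\infty\times}/E^\times$.
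\end{proof}

We call \emph{auxiliary} the $r$ places of $F$ below the $\fq_{w,n}$, and let $\Sigma_n$ be their union with $\Sigma$. Let $\lambda_{\bw,n}$ be the composite of $\lambda_{w,n}$ with complex conjugation, and put
\begin{align*}
\tilde\lambda_n&=(\lambda_{w,n})_{w\in S},&&\text{with values in }\tilde\Delta_n=(\Z/p^n)^S,\\
\lambda_n&=(\lambda_{w,n}-\lambda_{\bw,n})_{w\in S^+},&&\text{with values in }\Delta_n=(\Z/p^n)^{S^+}.
\end{align*}
Thus $\Delta_n$ is a quotient of $\tilde\Delta_n$. We view characters $\nu$ of these groups as Hecke characters of $E$.

A character $\nu$ of $\Delta_n$ is trivial on $\A_F^\times$ and at $\Sigma-S$, unramified at $S$, and ramified only at split places. So the twisted family $\X\ot\nu$ is locally distinguished, it satisfies $(\star)$ wherever $\X$ does, and \S\ref{used} applies to it. We identify its ambient family with $\X^\sharp$, and denote its objects by $\cL_{p,\nu}$, $\cP_\nu$, $\cC_\nu$. Define elements of $R$ by
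$$\cE^+_{n,\nu}=\prod_{w\in S^+}L((\cV\ot\nu)_{\fq_{w,n}},0)^{-1},\qquad\cE^-_{n,\nu}=\prod_{w\in S^+}L((\cV\ot\nu)_{\bar\fq_{w,n}},0)^{-1},\qquad\cE_{n,\nu}=\cE^+_{n,\nu}\cE^-_{n,\nu}.$$
By Lemma \ref{chars}(2), the sequences $\cE^\pm_{n,1}$ converge coefficientwise to units $\cE^\pm\in R^\times$.

\subsection{Limits}\label{limits}
From now on we extend scalars from $L$ to $\C_p$. Fix a nonprincipal ultrafilter on the positive integers. Given Banach spaces $N_n$ over $\C_p$, let $N_\infty$ be the space of bounded sequences modulo those that tend to zero along the ultrafilter. It is a vector space over the field $K:=(\C_p)_\infty$.

Let $x_n$ be a power series in the coordinates of $R$, with coefficients in $N_n[\tilde\Delta_n]$. We give this space the supremum norm. We say that $(x_n)$ is \emph{bounded} if the coefficient of each monomial is bounded as $n$ varies. In that case choose integer lifts of the elements $\delta\in\tilde\Delta_n$, substitute
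$$[\delta]\mapsto\exp\Bigl(p^{-b}\sum_{w\in S}\delta_wt_w\Bigr),$$
and take the class in $N_\infty$ of each coefficient. A change of lifts alters each coefficient by $O(p^n)$. So we obtain a well-defined power series $\lim x_n$, and this operation respects sums and products. For $N_n=\C_p$ the limit lies in
$$\tilde R_\infty:=R_K\llbracket t_w:w\in S\rrbracket,$$
where $R_K$ is the ring of power series over $K$ in the coordinates of $R$. For $\Delta_n$ in place of $\tilde\Delta_n$, the limit lies in $R_\infty:=\tilde R_\infty/(t_w+t_\bw)_{w\in S^+}$. Setting all $t_w=0$ corresponds to evaluating at $\nu=1$. Let $\fm_\infty$ be the maximal ideal of $R_\infty$.

Boundedness will always come from the following remark. The integral Hecke ring $\mathbf J$ of $\X^\sharp$ has compact image in each $R/\fm^N$, and $f(M)$ has compact image in each $\cV_0/\fm^N\cV_0$.

For $w\in S$, the limit of the characters $\mu_w\cdot[\tilde\lambda_n]$ of $E_w^\times$ is
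$$\bmu_w=\mu_w\cdot\exp(t_w\ord_w),\qquad\text{and}\qquad\bl_w:=\dd\bmu_w(q_v)=\ell_w+t_w .$$
Let $I_w$ be the ideal of the locus $\bmu_w=1$, in $\tilde R_\infty$ or in any of its quotients. It is generated by $J_w$ and $\log\bmu_w(q_v)$. Let $X_w$ be the space of linear forms spanned by the coordinates that generate $J_w$ and by $\bl_w$. In $\tilde R_\infty$ the generators of all the $I_w$ together form part of a system of coordinates. Therefore
\begin{equation}\label{transv}
\bigcap_{w\in S}I_w=\prod_{w\in S}I_w\qquad\text{in }\tilde R_\infty .
\end{equation}
In the graded ring of $R_\infty$, we take as variables the coordinates of $R$ and the $\bl_w$ for $w\in S^+$.

\section{The $p$-adic $L$-function}\label{an}

\subsection{Statement}
Let $\cL_n\in R[\Delta_n]$ be the element whose value at each character $\nu$ is $\cE_{n,\nu}\cL_{p,\nu}$.

\begin{prop}\label{propL}
The sequence $(\cL_n)$ is bounded. Its limit $\cL_\infty\in R_\infty$ lies both in $\fu R_\infty$ and in $\prod_{w\in S}I_w$.
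\end{prop}

To prove this we construct $\cL_n$ afresh, keeping track of denominators. Fix an isomorphism $\overline\Q_p\cong\C$.

\subsection{A Rankin--Selberg kernel}
For a holomorphic Hilbert modular form $\varphi$ of parallel weight $k$, and a finite id\`ele $y$, let $a(\varphi,y)=|y|^{-k/2}W_\varphi(\mathsf d(y))$ be its Fourier coefficient. If $\varphi$ and $\varphi'$ have no constant term along the upper Borel subgroup, then
\begin{equation}\label{prod}
a(\varphi\varphi',y)=\sum_{\beta+\beta'=1}a(\varphi,\beta y)\,a(\varphi',\beta'y),
\end{equation}
where $\beta,\beta'\in F$ are totally positive. In weight two, $a(\mathrm U_v\varphi,y)=a(\varphi,\varpi_vy)$ when $y_v$ is integral.

Call a form of weight two \emph{integral} if it is fixed by $\mathsf n(\OO_{F,p})$ and its coefficients, constant terms included, lie in $\overline\Z_p$. Integral forms are stable under the $\mathrm U_v$ and $e^{\ord}$. They are also stable under $\GL_2(\A_F^{p\infty})$, by the $q$-expansion principle on the Igusa tower \cite[\S\S4--5]{DR}.

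Let $\Sigma_n^\circ$ be the set of $v\in\Sigma_n$ with $v\nmid p$ and $v\neq v_0$. Let $\mathcal G_n$ be the product of $\OO_{F,p}^\times$, the ray class group of $F$ of conductor $\fn p^\infty$, and the ray class group of $E$ of conductor $\mathfrak f_np^\infty$. Here $\mathfrak f_n$ is supported on $\Sigma_n^\circ$, and is large enough for $(\alpha,\omega,\chi[\tilde\lambda_n])$ to define a character of $\mathcal G_n$ with values in $\mathbf J[\tilde\Delta_n]$.

Let $(\alpha,\omega,\chi')$ be any character of $\mathcal G_n$ of finite order. Put $\omega'=\eta\chi'_{|\A_F^\times}$ and $\xi=(\omega\omega')^{-1}$, a totally odd character. We define two holomorphic forms of weight one with factorisable coefficients: a form $\theta$ in the automorphic induction of $\chi'$, and an Eisenstein series $\Phi$ induced from $(1,\xi)$, with local sections $\phi_v$.
\begin{itemize}
\item For $v\notin\Sigma_n$, both are spherical, with $a_v(1)=1$.
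\item For $v=v_0$, $\theta$ is spherical with $a_v(\theta,1)=1$, and $a_v(\Phi)=1_{\OO_v^\times}$.
\item For $v\in\Sigma_n^\circ$, we take $a_v(\theta)=1_{\OO_v^\times}$. The section $\phi_v$ equals $\xi_v(d)$ at $\mat abcd\in K_0(\varpi_v^N)$ and vanishes on the rest of $\GL_2(\OO_v)$, with $N$ large in terms of $\mathcal G_n$. Thus
$$a_v(\Phi,y)=\xi_v(y)\int_{|x|\geq\Nv^N}\xi_v(-x)\,|x|^{-1}\psi_v(-xy)\,dx .$$
\item For $v|p$, we take $a_v(\theta)=\alpha_v\omega'_v1_{\OO_v^\times}$. The section $\phi_v$ is supported on the big cell, with $\phi_v(\mathsf w\mathsf n(x))=1_{\OO_v}(x)$. Thus $a_v(\Phi)=\xi_v1_{\OO_v}$.
\end{itemize}
For $w\in S$ above $v$, let $\theta^w$ be defined like $\theta$, except that $a_v(\theta^w)=\chi'_\bw1_{\OO_v}$.

Each of these forms has, at some place, a compactly supported Kirillov function. So it has no constant term along the Borel subgroup. Each coefficient is a finite linear combination of values of the character $(\alpha,\omega,\chi')$, with coefficients in $\overline\Z_p$ that do not depend on the character. By \eqref{prod}, $\theta\Phi$ and $\theta^w\Phi$ therefore define measures on $\mathcal G_n$ with values in integral forms.

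At $v\in\Sigma_n^\circ$ these products are fixed by $K_1(\fn)_v\cap K_0(\varpi_v^N)$, because $\omega'\xi=\omega^{-1}$. At $v_0$ they are fixed by $K_0(\varpi_{v_0}^2)$. Let $\Tr$ be the trace from this tame level to $K_1(\fn)$. It is a sum of translates, so it preserves integrality.

For a point $z'=(\sigma,\chi')$ of trivial weight, let $\varphi\in\sigma^\vee$ be the normalised ordinary form that is new away from $p$. Its $\mathrm U_v$-eigenvalue is $\alpha_v\omega_v^{-1}(\varpi_v)$. Hida's cuspidal Hecke algebra of tame level $\fn$ is \'etale over the weight space at $\pi^\vee$. The resulting idempotent is a finite sum $\sum_ij_iT_i$, with Hecke operators $T_i$ and functions $j_i$ regular near $z$, \emph{all independent of $n$}. For $z'$ near $z$, the operator $\sum_ij_i(z')T_ie^{\ord}$ projects the cuspforms with the same tame level and torus character as $\varphi$ onto the line of $\varphi$.

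Now $a(T_ie^{\ord}\Tr(\theta\Phi),1)$ is a $\overline\Z_p$-valued measure on $\mathcal G_n$. Integrate $(\alpha,\omega,\chi[\tilde\lambda_n])$ against it, multiply by $j_i$, and sum over $i$. Do the same with $\theta^w$. We obtain \emph{bounded} sequences
$$\Lambda_n,\ \Lambda_n^w\ \in R[\tilde\Delta_n].$$
When $\theta$ is cuspidal, $\Lambda_n(z',\nu)$ is the coefficient of $\varphi$ in $e^{\ord}\Tr(\theta\Phi)$, the kernel being formed with $\chi'\nu$.

\subsection{Comparison and divisibility}

\begin{lemm}\label{compare}
There is a unit $U\in R^\times$, independent of $n$, such that the image of $\Lambda_n$ in $R[\Delta_n]$ is $U\cL_n$.
\end{lemm}

\begin{proof}
Let $\nu$ be a character of $\Delta_n$, and let $z'=(\sigma,\chi')$ be a point of trivial weight near $z$ for which $\theta$ is cuspidal. Write $\doteq$ for equality up to the value at $z'$ of a function that is a unit at $z$ and is independent of $n$ and $\nu$. Since $\nu$ is trivial on $\A_F^\times$, signs and changes of additive character can be ignored.

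Let $\varphi^*\in\sigma$ be the antiholomorphic form that is new away from $p$ and has, at $v|p$, the Whittaker function
$$W_v^*=\Nv^m\alpha_v(\varpi_v)^{-m}\,\mathsf w\,\mathsf d(\varpi_v^m)W_v^{\ord}\qquad(m\gg0),$$
where $W_v^{\ord}$ has Kirillov function $\alpha_v|\cdot|1_{\OO_v}$. Then $\Lambda_n(z',\nu)$ is the ratio of Petersson products $\langle\Tr(\theta\Phi),\varphi^*\rangle/\langle\varphi,\varphi^*\rangle$. Up to $\doteq$, the form $\Phi$ is $L^{\Sigma_n}(1,\xi^{-1})$ times the Eisenstein series of $\ot\phi_v$, where $\phi_v(1)=1$ outside $\Sigma_n$. Rankin--Selberg unfolding of the numerator and denominator \cite{Ja} gives
$$\Lambda_n(z',\nu)\doteq\frac{L^{\Sigma_n}(1/2,\sigma_E\ot\chi'\nu)}{L^{\Sigma}(1,\sigma,\ad)}\cdot\frac{\prod_{v\in\Sigma_n}Z_v}{\prod_{v\in\Sigma}(W_{\varphi,v},W_v^*)} .$$
Here $(\ ,\ )$ is the Kirillov pairing, and $Z_v$ is the local integral $\int W_v^*W_{\theta,v}\phi_v$ multiplied by the index of the trace at $v$. Maximal compact subgroups have volume one.

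For $v\in\Sigma_n^\circ$, the integral is the volume of $K_0(\varpi_v^N)$. So $Z_v$ is the volume of $K_0(\fn)_v$, and it equals $1$ at the auxiliary places.

At $v=v_0$, the trace multiplies the spherical vector of $\Phi$ by a constant times
$$(1-\xi(\varpi_v)\Nv^{-1})(1-\xi(\varpi_v)^{-1}\Nv^{-1}),$$
as one sees by pairing with the dual spherical vector. Since $\xi=\eta$ at $z$, we get $Z_v\doteq1$.

For $v\in\Sigma$ prime to $p$, the pairing $(W_{\varphi,v},W_v^*)$ equals $\zeta_v(1)L_v(1,\sigma,\ad)/\zeta_v(2)$ if $v\nmid\fn$. Otherwise it is one of $1$, $\zeta_v(1)$, $\zeta_v(2)$, and we restrict to a dense set of $z'$ on which this value is constant. In both cases it is $\doteq1$.

Let $v|p$. By \cite[\S A.3]{Di22}, $(W_{\varphi,v},W_v^*)\doteq\gamma(\alpha_v^2\omega_v^{-1}|\cdot|^2)^{-1}$. Both $W_v^*$ and $W_{\theta,v}$ are fixed by $\mathsf n(\OO_v)$, and $\mathsf wW_v^*$ has Kirillov function $\pm\alpha_v|\cdot|1_{\varpi_v^{-m}\OO_v}$. For large $m$, the local functional equation therefore gives
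\begin{align*}
Z_v&\doteq\int_{F_v^\times}(\mathsf wW_{\theta,v})(\mathsf d(y))\,\alpha_v(y)|y|^{1/2}\,d^\times y\\
&\doteq\gamma(1,\theta_v\ot\alpha_v)^{-1}\int_{F_v^\times}a_v(\theta,y)\,(\alpha_v\omega_v')^{-1}(y)\,d^\times y\ \doteq\ \prod_{w|v}\gamma(\mu_w\nu_w|\cdot|_w)^{-1}.
\end{align*}

Compare with \eqref{interp} for the twisted family. By (H), the $L$-factors at the places of $\Sigma$ prime to $p$ are $\doteq1$. So $\Lambda_n(z',\nu)\doteq\cE_{n,\nu}(z')\cL_{p,\nu}(z')$ for a dense set of $z'$.
\end{proof}

\begin{lemm}\label{improved}
For $w\in S$, we have $\Lambda_n\equiv\bigl(1-(\mu_w[\tilde\lambda_n])(\varpi_w)^{-1}\bigr)\Lambda_n^w$ modulo $J_w$.
\end{lemm}

\begin{proof}
By (H), we may check this at a character $\nu$ of $\tilde\Delta_n$ and a point of trivial weight where $\mu_w$ is unramified and $\theta$ is cuspidal. Absorb $\nu$ into $\chi'$. On $\OO_v^\times$ we have $\alpha_v\omega'_v=\chi'_\bw$. So $\theta^w\Phi$ has the same torus character as $\theta\Phi$, and
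$$a(\theta^w-\theta,\varpi_vy)=\chi'_\bw(\varpi_v)\,a(\theta^w,y).$$
Suppose that $y_v$ is integral. In a nonzero term of \eqref{prod} for $a((\theta^w-\theta)\Phi,\varpi_vy)$, the element $\beta y_v$ is integral, hence so is $\beta'y_v$. Then $a(\Phi,\varpi_v\beta'y)=\xi(\varpi_v)a(\Phi,\beta'y)$, and we obtain
$$\mathrm U_v\bigl((\theta^w-\theta)\Phi\bigr)=(\chi'_\bw\xi)(\varpi_v)\cdot\theta^w\Phi .$$
Now take the coefficient of $\varphi$, and note that $\chi'_\bw\xi/(\alpha_v\omega_v^{-1})=\mu_w^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propL}]
By Lemma \ref{improved} and \eqref{transv}, $\lim\Lambda_n$ lies in $\prod_wI_w\subset\tilde R_\infty$. By Lemma \ref{compare}, $(\cL_n)$ is bounded and $U\cL_\infty$ is the image of that limit. Finally, each $\cL_n$ vanishes modulo $\fu$, by (L).
\end{proof}

\section{Heegner classes}\label{heeg}

\subsection{Twisted classes}
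A character $\nu$ of $\Delta_n$ defines, through the $\mathrm H$-coordinate, a locally constant function on the Shimura curves of small enough level. Multiplication by it carries the homology of $\X$ to that of $\X\ot\nu$, commutes with the action of $\mathrm G$, and is compatible with Poincar\'e duality. In this way we view $f$ as a section for $\X\ot\nu$, and $f^\vee$ as a section for the dual family. In \eqref{defP}, twisting inserts the weight $\nu(y)$.

Let $\tau_n^\pm$ be the product, over the auxiliary places $v$, of the operators
$$(1-\Nv^{-1})\sum_{j\in\OO_v/\varpi_v}\psi_v(\mp j/\varpi_v)\,\mathsf n(j/\varpi_v).$$
At these places we identify $E_v^\times$ with the diagonal torus, with $\fq_{w,n}$ in the upper left corner.

\begin{lemm}\label{tau}
We have $\cC_\nu(\tau_n^+f,\tau_n^-f^\vee)=\cE_{n,\nu}\,\cC(f,f^\vee)$. For $\nu=1$, in the toric coinvariants at any classical point, $\tau_n^+$ multiplies a vector spherical outside $\Sigma$ by $\cE^+_{n,1}$. Likewise $\tau_n^-$ multiplies a dual vector by $\cE^-_{n,1}$.
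\end{lemm}

\begin{proof}
In the Kirillov model for $\psi_v^{\pm1}$, the operator sends the normalised spherical vector to $(\Nv-1)1_{1+\varpi_v\OO_v}$. Its zeta integral against a tamely ramified character is $1$. The zeta integral of the spherical vector against an unramified character is the $L$-factor. This proves the assertions for $\nu=1$.

The local factor of $Q$ is a constant, independent of $\nu$, times the product of the two zeta integrals divided by their $L$-factors \cite[\S4.2]{Di22}. At all other places the factors of $\cC$ are unchanged by $\nu$. This proves the first assertion at classical points, hence everywhere.
\end{proof}

Let $G_E$ act on $\cV[\Delta_n]$ through $\cV\ot[\lambda_n]$. Let $\cP_n\in\Hf(E,\cV_0[\Delta_n])$ be the class with components $\cP_\nu(\tau_n^+f)$. Define the dual class $\cP_n^\vee$ from $\tau_n^-f^\vee$. Under $(\star)$, \eqref{GZ} and Lemma \ref{tau} give
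\begin{equation}\label{GZn}
h_{\cV}(\cP_n,\cP_n^\vee)\equiv\cC(f,f^\vee)\cdot\cL_n\pmod{\fu\fs}.
\end{equation}

\subsection{Their initial form}
On all the coefficient modules below, $g_0-1$ is invertible. So a cohomology class of $G_E$ or $G_{E^{\ab}}$ has a unique cocycle vanishing at $g_0$, which we call \emph{normalised}. It is obtained from any cocycle $c'$ as $g\mapsto c'(g)-(g-1)(g_0-1)^{-1}c'(g_0)$. A normalised cocycle of $G_E$ is determined by its restriction to $G_{E^{\ab}}$, through
\begin{equation}\label{ext}
c(g)=(g_0-1)^{-1}g\,c(g^{-1}g_0g).
\end{equation}
Let $c_n$ be the normalised cocycle of $\cP_n$, and $c_P$ that of $P:=P_\Pi(f^\flat)$. Spaces of cochains carry the supremum norm.

\begin{prop}\label{propP}
The sequence $(c_n)$ is bounded. Its limit $c_\infty$, a power series in the variables of $R_\infty/\fu R_\infty$, has no terms of degree less than $r$. Its term of degree $r$ is
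$$\cE^+(z)\prod_{w\in S^+}\bl_w\cdot c_P .$$
The same holds for the dual classes, with $\cE^-$, $\bl_\bw$ and $P^\vee:=P_{\Pi^\vee}(f^{\vee\flat})$.
\end{prop}

\begin{proof}
\emph{Boundedness.} The class $\cP_n$ is the image under $f$ of
\begin{equation}\label{defPn}
\lim_m\ \frac{p^{m[F:\Q]}}{|Y'_{m,n}|}\sum_{y\in Y'_{m,n}}\mathrm{AJ}\bigl([y\tau_n^+\gamma_m]e^{\ord}\bigr)\,\mathrm U_p^{-m}\ot[\lambda_n(y)].
\end{equation}
Here $Y'_{m,n}$ is obtained from $Y'_m$ by multiplying the conductor by the auxiliary primes. The points lie on the curves $Z_m$, which do not depend on $n$. As $e^{\ord}$ kills $H_0$, their Abel--Jacobi images are integral. The index $|Y'_{m,n}|/|Y'_m|$ divides the product of the $\Nv-1$ over the auxiliary places, and this product divides $\tau_n^+$. So \eqref{defPn} has a denominator bounded independently of $n$, and $(c_n)$ is bounded.

\smallskip
\emph{Vanishing modulo $I_w$.} Let $w\in S$, above $v$. We modify \eqref{defPn} at $v$ only. Replace the $v$-component of $\gamma_m$ by $1$ if $w\in S^+$, and by $\mathsf w_0$ otherwise. Remove $v$ from the conductor of the class group, and drop the $v$-parts of $p^{m[F:\Q]}$ and $\mathrm U_p^{-m}$.

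Changing a representative $y$ by an element of $\OO_{E,v}^\times$ now moves the CM point by a diamond operator. By the definition of $\mu_w$, these operators act on the family through the values of $\mu_w$ on the units. Let $M_m^w$ be the coinvariants of $M_m$ under them. The modified sum is well defined in $H^1(E^{\ab},M_m^w)[\Delta_n]$, after clearing a denominator bounded as before. These sums are compatible as $m$ varies, by the Hecke relation of \cite[\S A.2]{Di22} at the places $v'\ne v$ above $p$. Applying $f$, we get a bounded sequence of normalised cocycles $c_n^w$ of $G_{E^{\ab}}$, with values in $(\cV_0/J_w\cV_0)[\Delta_n]$.

At a point $\Pi'$ of trivial weight where $\mu_w$ is unramified, the $\nu$-component of $c_n^w$ represents $P_{\Pi'\ot\nu}(\tau_n^+f')$. Here $f'$ is $\gamma^{\ord}f$ with its $v$-component replaced by $f_v$ or $\mathsf w_0f_v$. These points are dense in the locus of $J_w$. So Lemma \ref{dist} gives, on $G_{E^{\ab}}$,
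$$c_n\equiv\pm\zeta_v(1)\bigl(1-(\mu_w[\lambda_n])(\varpi_w)^{-1}\bigr)\,c_n^w\pmod{J_w}.$$
Using \eqref{ext} and passing to the limit, we find that $c_\infty$ vanishes modulo $I_w$.

It follows that the initial form of $c_\infty$ vanishes modulo $X_w$, for every $w\in S$. Modulo $\fu$ we have $\bl_\bw=-\bl_w$, so the ideals $(X_w)$ are generated by variables. A monomial lying in both $(X_w)$ and $(X_\bw)$ is divisible either by $\bl_w$, or by one generator of $J_w$ and one of $J_\bw$. Hence $c_\infty$ has order at least $r$, and its term of degree $r$ is a multiple of $\prod_{w\in S^+}\bl_w$. The multiple can be read off modulo $\fm$, where $\bl_w=t_w$.

\smallskip
\emph{Reduction modulo $\fm$.} By (P) and Lemma \ref{dist},
$$\cP_n(z)=\prod_{w\in S^+}\bigl(1-[\lambda_n(\varpi_w)]^{-1}\bigr)\cdot P_n,$$
where $P_n\in H^1(E,V[\Delta_n])$ has components $P_{\Pi\ot\nu}(\tau_n^+f^\flat)$. The vector $f^\flat$ does not depend on $n$ or $\nu$, because $\nu$ is trivial at the non-exceptional places above $p$.

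Thus $P_n$ is the image under $f^\flat$ of the Abel--Jacobi class of an average of CM cycles $[y\tau_n^+]\ot[\lambda_n(y)]$. These lie on a fixed Shimura curve, and have coefficients in a fixed lattice of the local system of $\Pi$. As above, the average has a bounded denominator. So does the Abel--Jacobi map of that curve: one may first apply a fixed Hecke operator that kills $H_0$ and is invertible on $\Pi$. The normalised cocycles of the $P_n$ are therefore bounded. By Lemma \ref{tau}, their limit has constant term $\cE^+(z)c_P$. As $1-e^{-t_w}=t_w+\cdots$, this proves the formula.

For the dual classes $\nu$ is replaced by $\nu^{-1}$, and $\mu_w$ by $\mu_\bw$. The argument is otherwise the same.
\end{proof}

\section{Heights, and proofs of the main theorems}\label{final}

\subsection{The limit of the Selmer complexes}
Let $C_n^\bullet$ be the Selmer complex of $\cV[\Delta_n]$ for $G_{E,\Sigma_n}$, with $\cV_w^+=0$ for $w\nmid p$ (\cite{Ne}, \cite[\S5.3]{Di22}). We form it modulo each $\fm^N$ and take the inverse limit. Let $C_n^{\vee\bullet}$ be the Selmer complex of the Kummer dual.

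A $1$-cocycle is a tuple $(c,(c_w^+),(y_w))$, where $c$ is a global cocycle, $c_w^+$ is a local cocycle valued in $\cV_w^+[\Delta_n]$, and $c_{|G_{E_w}}-c_w^+=dy_w$. Fix $R$-module complements to the $\cV_w^+$. We call the tuple \emph{normalised} if $c$ is normalised and each $y_w$ lies in the complement. Each class has a unique normalised representative.

The cup product of $C_n^\bullet$ and $C_n^{\vee\bullet}$ lands in compactly supported cochains. The invariant map, from compactly supported $3$-cocycles with values in $\Z_p(1)$ to $\Z_p$, extends to a $\Z_p$-valued linear form on all $3$-cochains. Indeed the cocycles form a saturated submodule, and $\Z_p$ is complete. We obtain pairings $\langle\ ,\ \rangle\colon C_n^i\times C_n^{\vee,3-i}\to R[\Delta_n]$, and on $1$-cochains we put
$$\beta(x,x^\vee):=\langle dx,x^\vee\rangle=\pm\langle x,dx^\vee\rangle .$$
By definition, $h_{\cV}$ is $\beta$ modulo $\fu^2$, evaluated on lifts of cocycles modulo $\fu$. The pairing $h$ is obtained in the same way with $\fm$ in place of $\fu$.

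Choose $R$-bases of $\cV$ and of the $\cV_w^+$. Then $C_n^i$ consists of power series with coefficients in $N_n^i[\Delta_n]$, where $N_n^\bullet$ is the Selmer complex of $V$ for $\Sigma_n$. The Taylor coefficients of $d$ and $\langle\ ,\ \rangle$ are bounded uniformly in $n$. So \S\ref{limits} gives a complex $C_\infty^\bullet$ of power series in the variables of $R_\infty$, with coefficients in $N_\infty^\bullet$. It also gives a dual complex, and an $R_\infty$-bilinear form $\beta$.

For $1$-cocycles $x\in N_\infty^1$ and $x^\vee\in N_\infty^{\vee,1}$, let $\mathbf h(x,x^\vee)\in\fm_\infty/\fm_\infty^2$ be the value of $\beta$ on any lifts. We extend $\mathbf h$ linearly to polynomials with coefficients in cocycles. If $x$ and $x^\vee$ are $1$-cochains of orders at least $k$ and $l$, whose terms $x_k$ and $x_l^\vee$ of those degrees are cocycles, then
\begin{equation}\label{init}
\beta(x,x^\vee)\equiv\mathbf h(x_k,x_l^\vee)\pmod{\fm_\infty^{k+l+2}}.
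\end{equation}

A class in $\Hf(E,V)$ defines a normalised cocycle in $N_\infty^1$. Its components at the auxiliary places are $y_\fq=(\mathrm{Fr}_\fq-1)^{-1}c(\mathrm{Fr}_\fq)$, which are bounded by Lemma \ref{chars}(2). On such classes $\mathbf h$ specialises to $h$ at $t=0$, since enlarging $\Sigma$ does not change the height pairing. The proof of Lemma \ref{locht} takes place at $w$, where the limit is the representation $\cV_w\ot\exp(t_w\ord_w)$ of $G_{E_w}$. It therefore gives, for $x\in\Hf(E,V)$,
\begin{equation}\label{cols}
\mathbf h(x,[q_w^\vee])\in X_w,\qquad\mathbf h([q_{w'}],[q_w^\vee])=\delta_{ww'}\bl_w .
\end{equation}

Finally, \emph{a normalised cocycle in $N_\infty^1$ with $c=0$ is a linear combination of the $[q_w]$, $w\in S$.} Indeed each $y_w$ is then invariant in the quotient by $V_w^+$. For $w\in\Sigma-S$ we have $H^0(E_w,V_w^-)=0$, by definition if $w|p$ and by purity otherwise. At the auxiliary places, $\mathrm{Fr}_\fq-1$ has a bounded inverse for large $n$.

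\subsection{Proof of Theorem \ref{B}}\label{pfB}
Let $x_n=(c_n,(c_{n,w}^+),(y_{n,w}))$ be the normalised representative of $\cP_n$. In $\cV_{0,w}^-[\Delta_n]$ we have $c_n(g)=(g-1)y_{n,w}$ for all $g\in G_{E_w}$. We use this to bound the $y_{n,w}$.
\begin{itemize}
\item If $w\in\Sigma-S$, then $G_{E_w}$ acts trivially on $\Delta_n$, and $y\mapsto dy$ is injective on the finite-dimensional space $\cV^-_{0,w}/\fm^N$. So $(y_{n,w})$ is bounded.
\item If $w\in S$, inertia acts trivially on $\Delta_n$. By \S\ref{coord}, there is an inertia element $g$ such that $g-1$ acts on $\cV_{0,w}^-$ by a series of order exactly one. So a bound for $c_n$ modulo $\fm^{N+1}$ gives one for $y_{n,w}$ modulo $\fm^N$.
\item Let $\rho_n\in R_0[\Delta_n]$ be the product, over the auxiliary places $\fq$ of $E$, of the determinants of $\mathrm{Fr}_\fq-1$ on $\cV_0[\Delta_n]$. Then $(\rho_ny_{n,\fq})$ is bounded, by Cramer's rule. The limit of the $\rho_n$ is a unit, by Lemma \ref{chars}(2).
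\end{itemize}
Hence $\mathbf x:=(\lim\rho_n)^{-1}\lim(\rho_nx_n)$ is a normalised cocycle of $C_\infty^\bullet/\fu$, with global component $c_\infty$. Define $\mathbf x^\vee$ similarly. We lift both to power series that do not involve the $u_i$.

Suppose that $\mathbf x$ has order at least $k$. Its term $\mathbf x_k$ of degree $k$ has normalised cocycles as coefficients. Since $d\mathbf x\equiv0$ modulo $\fu$, \eqref{init} gives
\begin{equation}\label{ker}
\mathbf h(\mathbf x_k,x^\vee)\equiv0\pmod{\fu}\qquad\text{for every cocycle }x^\vee .
\end{equation}
If $k<r$, the global component of $\mathbf x_k$ vanishes by Proposition \ref{propP}. So $\mathbf x_k=\sum_wa_w[q_w]$. By \eqref{cols} and \eqref{ker}, $a_w\bl_w\equiv0$ modulo $\fu$, hence $a_w=0$. Thus $\mathbf x$ has order at least $r$.

By Proposition \ref{propP}, a nonzero multiple of $c_P$ is the global component of a coefficient of $\mathbf x_r$. So $c_P$ becomes a coboundary in $V_w^-\ot K$, hence in $V_w^-$, for each $w\in\Sigma$. This says that $P$ is in the Greenberg Selmer group, which equals $H^1_f(E,V)$ \cite[\S6.4]{Di22}. Choose a lift $\tilde P$. We then have
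\begin{equation}\label{xr}
\mathbf x_r=a\tilde P+\sum_{w\in S}a_w[q_w],\qquad a\equiv\cE^+(z)\prod_{w\in S^+}\bl_w,\qquad a_w\bl_w+a\,\mathbf h(\tilde P,[q_w^\vee])\equiv0\pmod{\fu}.
\end{equation}
The same holds for $\mathbf x_r^\vee$, with coefficients $a_w^\vee$ and $a^\vee\equiv\cE^-(z)\prod_{w\in S^+}\bl_\bw$.

Solve \eqref{xr} for the $a_w$, using $\bl_\bw\equiv-\bl_w$, and then set $t=0$. By Lemma \ref{tau}, $\mathbf x$ becomes the normalised cocycle of $\cE^+\cP(f)$. This is the formula of Theorem \ref{B}. \qed

\subsection{A uniqueness lemma}
Assume $(\star)$ from now on. In the graded ring of $R_\infty$, let $X$ be the span of the products $\prod_{w\in S}x_w$ with $x_w\in X_w$. It consists of forms of degree $2r$. Take each $x_w$ to be either $\bl_w$ or a coordinate generating $J_w$. Modulo the $u_i$, these products become distinct monomials up to sign. So
\begin{equation}\label{indep}
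\text{these products span $X$, and are linearly independent modulo $(u)$.}
\end{equation}

\begin{lemm}\label{alg}
A form $G$ of degree $2r+1$ that lies in the ideal $(X)$ and in $(u)\cdot(u,s)$ is zero.
\end{lemm}

\begin{proof}
It suffices to check this after restricting $(u_i)$ to an arbitrary line. So we may assume that there is a single variable $u$. We first show that $u$ is not a zero-divisor modulo $(X)$.

For $w\in S^+$, let $A_w$ be the polynomial ring in $u$, $\bl_w$ and the generators of $J_w$, $J_\bw$. Let $\mathfrak a_w=(X_w)(X_\bw)\subset A_w$. By \eqref{sum}, $\bl_\bw=\kappa u-\bl_w$ for some scalar $\kappa$. If $\kappa=0$, the generators of $\mathfrak a_w$ do not involve $u$. If $\kappa\ne0$, then $X_w\cap X_\bw=0$, so $\mathfrak a_w$ is the intersection of the primes $(X_w)$ and $(X_\bw)$, and neither of them contains $u$. In both cases the graded $K[u]$-module $A_w/\mathfrak a_w$ is torsion-free, hence free. So $\mathfrak a_w$ is a direct summand of $A_w$ over $K[u]$. Taking the tensor product over $K[u]$ and adjoining the remaining variables, we see that $(X)$ is a direct summand of the whole ring. This proves the claim.

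Write $G=uG'$. Then $G'\in(X)$ has degree $2r$, so $G'\in X$. Also $G'\in(u,s)$. The elements of $X$ do not involve the $s_j$, so $G'\in(u)$. By \eqref{indep}, $G'=0$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
Choose $f$, $f^\vee$ so that $C:=\cC(f,f^\vee)(z)\neq0$, and put $\epsilon=\cE^+(z)\cE^-(z)$.

\smallskip
\emph{The analytic side.} By Proposition \ref{propL}, $\cL_\infty$ is an $R_\infty$-linear combination of products of generators of the $I_w$. Since $\cL_\infty\in\fu R_\infty$, \eqref{indep} shows that the coefficients of this combination lie in $\fm_\infty$. So $\cL_\infty$ has order at least $2r+1$, and its term $\cL_{\infty,2r+1}$ of that degree lies in $(X)$. Multiply \eqref{GZn} by $\rho_n$ and its dual analogue, and pass to the limit. By \eqref{init} we get
\begin{equation}\label{one}
\mathbf h(\mathbf x_r,\mathbf x_r^\vee)\equiv C\,\cL_{\infty,2r+1}\pmod{(u)(u,s)}.
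\end{equation}

\emph{The regulator.} Let $D$ be the determinant that defines $\Reg(P,P^\vee)$, formed with $\mathbf h$ in place of $h$. By \eqref{cols}, its column indexed by $w$ has entries in $X_w$. So $D\in(X)$.

Put $\bl=\prod_{w\in S}\bl_w$, $m_w=\mathbf h(\tilde P,[q_w^\vee])$ and $m_w^\vee=\mathbf h([q_w],\tilde P^\vee)$. Then $D/\bl=\mathbf h(\tilde P,\tilde P^\vee)-\sum_wm_wm_w^\vee/\bl_w$. Expanding $\mathbf x_r$ and $\mathbf x_r^\vee$ as in \eqref{xr}, we find the identity
$$\bl\cdot\mathbf h(\mathbf x_r,\mathbf x_r^\vee)=aa^\vee D+\sum_{w\in S}\frac{\bl}{\bl_w}\,(a_w\bl_w+am_w)(a_w^\vee\bl_w+a^\vee m_w^\vee).$$
By \eqref{xr}, the sum lies in $(u)^2$, and $aa^\vee\equiv\epsilon\bl\not\equiv0$ modulo $(u)$. By \eqref{ker}, the left-hand side lies in the prime ideal $(u)$. So $D\in(u)$, and $\bl\cdot(\mathbf h(\mathbf x_r,\mathbf x_r^\vee)-\epsilon D)\in(u)^2$. As $(u)^2$ is primary,
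\begin{equation}\label{two}
\mathbf h(\mathbf x_r,\mathbf x_r^\vee)\equiv\epsilon D\pmod{(u)^2}.
\end{equation}

\emph{Conclusion.} By \eqref{one} and \eqref{two}, Lemma \ref{alg} applies to $C\cL_{\infty,2r+1}-\epsilon D$. So this form is zero. Now set $t=0$. The series $\cL_\infty$ becomes $\cE^+\cE^-\cL_p$, and $D$ becomes $\Reg(P,P^\vee)$. Therefore $\cL_p\in\fm^{2r+1}$ and
$$\Reg\bigl(P_\Pi(f^\flat),P_{\Pi^\vee}(f^{\vee\flat})\bigr)=C\cdot\dd^{2r+1}\cL_p .$$
By \eqref{Qflat}, this is the asserted formula for $f^\flat$, $f^{\vee\flat}$, and $Q(f^\flat,f^{\vee\flat})\neq0$. By multiplicity one, $f^\flat$ and $f^{\vee\flat}$ then span the toric coinvariants of $\Pi$ and $\Pi^\vee$. So the image of $P_\Pi$ is spanned by $P\in H^1_f(E,V)$, and the formula holds for all $f_1$, $f_2$. \qed

\subsection{Proof of Theorem \ref{C}}
Put $k_v=\dd\alpha_v-\frac12\dd\omega_v$ and $y=\dd\chi+\frac12\dd\omega\circ N_{E/F}$. By (H), the restrictions of the $k_v$ to the units and $y\in\Hom(\Gamma_E,L)$ are independent variables on the tangent space. For $w\in S$, \eqref{GS} gives
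$$k_v(q_v)=0,\qquad\dd\mu_w=y_w+k_v,\qquad\dd\mu_w^-=y_w-k_v,\qquad\ell_w=y_w(q_v).$$

\begin{lemm}\label{ellnz}
For every $w\in S$, the linear form $\ell_w$ is nonzero.
\end{lemm}

\begin{proof}
Suppose not. By class field theory, some element of $\OO_E[1/p]^\times\ot L$ maps to $q_v$ at $w$ and is trivial at all other places above $p$. Looking at valuations, we see that modulo $\OO_F^\times\ot L$ it is a nonzero multiple of a generator $\beta$ of a power of $w$. To reach a contradiction, we give a logarithm at the other places above $p$ that kills $\OO_F^\times$ but not $\beta$.

If some embedding $\sigma\colon E\to\overline\Q_p$ does not lie above $v$, take $x\mapsto\log\sigma(x/\bar x)$. It is nonzero at $\beta$, as $\sigma(\beta/\bar\beta)$ is a $p$-adic unit of infinite order. Otherwise the embeddings inducing $\bw$ form a CM type, and we take $\log\circ N_{E_\bw/\Q_p}$. The norm of $\beta$ is a $p$-adic unit with complex absolute value $N_{E/\Q}(\beta)^{1/2}\neq1$, so it is not a root of unity.
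\end{proof}

\begin{lemm}\label{locnz}
If $\Pi$ has trivial weight and $P_\Pi\neq0$, then the localisation of $P_\Pi$ at any $w|p$ is nonzero.
\end{lemm}

\begin{proof}
We use the $p$-adic analytic subgroup theorem \cite{FP}, in the following form. Let $x$ be an algebraic point of an abelian variety over $\overline\Q$. If the $p$-adic logarithm of $x$ lies in a subspace defined over $\overline\Q$, then so does the Lie algebra of the Zariski closure of $\Z x$.

At a fixed small level, $P_\Pi(f_1)$ is a rational multiple of the image under $f_1$ of the Kummer class of a point $x\in J(E)$, where $J$ is the Albanese variety of the Shimura curve. Let $A/E$ be the identity component of the Zariski closure of $\Z x$. If the localisation vanishes, then $\log_wx$ has no component in the Hecke eigenspace that the $f_1$ detect. The sum of the other eigenspaces is defined over $\overline\Q$, so it contains $\mathrm{Lie}\,A$.

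On the other hand, some $f_1\colon V_pA\ot L\to V$ is nonzero, hence surjective because $V$ is irreducible. It then maps $\mathrm{Lie}\,A\ot_EE_w\ot_{\Q_p}L$ onto $D_{\rm dR}(V_w)/\mathrm{Fil}^0\neq0$. This is a contradiction.
\end{proof}

By \cite[Theorem 1.2]{YZZ} and the positivity of the N\'eron--Tate height, $L'(V,0)\neq0$ if and only if $P_\Pi\ne0$. In view of Theorem \ref{A}, it remains to show that $P_\Pi\neq0$ implies $\Reg(P,P^\vee)\neq0$, where $P$ and $P^\vee$ span the images of $P_\Pi$ and $P_{\Pi^\vee}$.

Complex conjugation acts on CM points as an element of $\mathbf B^\times$ that normalises $E$. So it carries the line of $P$ to the line of $P^\vee$, and we may take $P^\vee$ to be the conjugate of $P$. Both then correspond to one class in $H^1(F,V_\pi\ot\mathrm{Ind}\,\chi)$. The duality on this representation is the product of an alternating form on $V_\pi$ and a symmetric form on $\mathrm{Ind}\,\chi$. At an exceptional $v$, the symmetric form pairs the lines belonging to $w$ and $\bw$. Hence the local components of Lemma \ref{locht} satisfy $(\tilde P_w^\vee,\tilde P_\bw^\vee)=(\tilde P_\bw,\tilde P_w)$ modulo $q_v$, up to a common nonzero scalar.

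By Lemmas \ref{locht} and \ref{ellnz}, we have an identity of rational functions
$$\frac{\Reg(P,P^\vee)}{\prod_{w\in S}\ell_w}=h(\tilde P,\tilde P^\vee)\pm\sum_{w\in S}\frac{(y_w+k_v)(\tilde P_w)\cdot(y_w-k_v)(\tilde P_w^\vee)}{y_w(q_v)} .$$
Fix $v=w\bw$ with $\mathcal L_v\neq0$. The first term on the right is linear. So the part of degree two in $k_v$ is a nonzero multiple of
$$k_v(\tilde P_w)\,k_v(\tilde P_\bw)\cdot\frac{\ell_w+\ell_\bw}{\ell_w\ell_\bw}.$$
By Lemma \ref{locnz}, neither $\tilde P_w$ nor $\tilde P_\bw$ is a multiple of $q_v$, so the first two factors are nonzero. By \eqref{sum} and the assumption $\mathcal L_v\neq0$, the numerator $\ell_w+\ell_\bw$ is nonzero. Thus $\Reg(P,P^\vee)\neq0$. \qed

\begin{thebibliography}{BDGP96}

\bibitem[BDGP96]{BDGP} K. Barr\'e-Sirieix, G. Diaz, F. Gramain and G. Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. 124 (1996).

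\bibitem[BDJ22]{BDJ} D. Barrera, M. Dimitrov and A. Jorza, \emph{$p$-adic $L$-functions of Hilbert cusp forms and the trivial zero conjecture}, J. Eur. Math. Soc. 24 (2022).

\bibitem[BG17]{BG} F. Bergunde and L. Gehrmann, \emph{On the order of vanishing of Stickelberger elements of Hilbert modular forms}, Proc. London Math. Soc. 114 (2017).

\bibitem[BD07]{BD} M. Bertolini and H. Darmon, \emph{Hida families and rational points on elliptic curves}, Invent. Math. 168 (2007).

\bibitem[Ca18]{Ca} F. Castella, \emph{On the exceptional specializations of big Heegner points}, J. Inst. Math. Jussieu 17 (2018).

\bibitem[DR80]{DR} P. Deligne and K. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. 59 (1980).

\bibitem[Di20]{Di20} D. Disegni, \emph{On the $p$-adic Birch and Swinnerton-Dyer conjecture for elliptic curves over number fields}, Kyoto J. Math. 60 (2020).

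\bibitem[Di22]{Di22} D. Disegni, \emph{The universal $p$-adic Gross--Zagier formula}, Invent. Math. 230 (2022), 509--649; Correction, Invent. Math. 243 (2026), 243--244.

\bibitem[Di23]{Di23} D. Disegni, \emph{$p$-adic $L$-functions via local-global interpolation: the case of $\GL_2\times\mathrm{GU}(1)$}, Canad. J. Math. 75 (2023).

\bibitem[FP15]{FP} C. Fuchs and D. H. Pham, \emph{The $p$-adic analytic subgroup theorem revisited}, $p$-Adic Numbers Ultrametric Anal. Appl. 7 (2015).

\bibitem[GS93]{GS} R. Greenberg and G. Stevens, \emph{$p$-adic $L$-functions and $p$-adic periods of modular forms}, Invent. Math. 111 (1993).

\bibitem[Hi91]{Hi} H. Hida, \emph{On $p$-adic $L$-functions of $\GL(2)\times\GL(2)$ over totally real fields}, Ann. Inst. Fourier 41 (1991).

\bibitem[Ja72]{Ja} H. Jacquet, \emph{Automorphic forms on $\GL(2)$, Part II}, Lecture Notes in Math. 278, Springer, 1972.

\bibitem[MTT86]{MTT} B. Mazur, J. Tate and J. Teitelbaum, \emph{On $p$-adic analogues of the conjectures of Birch and Swinnerton-Dyer}, Invent. Math. 84 (1986).

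\bibitem[MB19]{MB} S. Molina Blanco, \emph{Anticyclotomic $p$-adic $L$-functions and the exceptional zero phenomenon}, Trans. Amer. Math. Soc. 372 (2019).

\bibitem[Ne06]{Ne} J. Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque 310 (2006).

\bibitem[PR87]{PR} B. Perrin-Riou, \emph{Points de Heegner et d\'eriv\'ees de fonctions $L$ $p$-adiques}, Invent. Math. 89 (1987).

\bibitem[Sp14]{Sp} M. Spie\ss, \emph{On special zeros of $p$-adic $L$-functions of Hilbert modular forms}, Invent. Math. 196 (2014).

\bibitem[Sw20]{Sw} N. Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.

\bibitem[TW95]{TW} R. Taylor and A. Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. 141 (1995).

\bibitem[Ve16]{Ve} R. Venerucci, \emph{Exceptional zero formulae and a conjecture of Perrin-Riou}, Invent. Math. 203 (2016).

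\bibitem[YZZ13]{YZZ} X. Yuan, S.-W. Zhang and W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Studies 184, Princeton, 2013.

\end{thebibliography}

\end{document}
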